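\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Generic non-compactness for the vacuum constraints]{Generic non-compactness for the vacuum Einstein-Lichnerowicz constraint system}
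\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the conformal formulation of the vacuum Einstein constraints is generically non-compact in every dimension $n\ge3$. On a closed manifold without conformal Killing fields, consider Baire-generic seed data in the usual class $W^{1,p}$, $n<p<\infty$, whose mean curvature has a zero. Then the fully coupled system has either no solution or infinitely many, with unbounded volumes. Every solution is a limit of blowing-up solutions, and every continuous positive superharmonic function occurs as a blow-up profile. Blow-up of this kind is impossible for a Lipschitz mean curvature. On $\RR^n$ we obtain infinitely many asymptotically flat solutions for a generic small mean curvature in $H^\infty$, hence for smooth data.

The bubbles are built by homogenization: through the coupling, a finely oscillating mean curvature creates an effective focusing nonlinearity.
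\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the results}

Let $(M,g)$ be a smooth, closed, connected Riemannian manifold of dimension $n\ge3$ with no non-trivial conformal Killing field. This condition is generic \cite{BCS}. Set
\[ N=\frac{2n}{n-2},\qquad \kappa=\frac{4(n-1)}{n-2},\qquad \alpha=\frac{n-1}{n}. \]
We study the vacuum Einstein-Lichnerowicz constraint system
\begin{equation}\label{sys}
\left\{\begin{aligned}
\kappa\triangle_g u+S_gu+\alpha\tau^2u^{N-1}&=\frac{|\sigma+\cL_gW|_g^2}{u^{N+1}},\\
\dv_g\cL_gW&=\alpha\,u^Nd\tau .
\end{aligned}\right.
\end{equation}
Here $\triangle_g=-\dv_g\nabla$, $S_g$ is the scalar curvature, and $\cL_gW_{ij}=\nabla_iW_j+\nabla_jW_i-\frac2n(\dv_gW)g_{ij}$. The \emph{seed data} are a function $\tau$ and a symmetric, trace-free, divergence-free tensor $\sigma$. A solution $(u,W)$ with $u>0$ gives the vacuum initial data set
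\[ \hat g=u^{N-2}g,\qquad \hat K=u^{-2}(\sigma+\cL_gW)+\frac\tau n\hat g, \]
which has mean curvature $\tau$ and volume $\int_Mu^Ndv_g$. The purpose of the conformal method is to parametrize initial data by seed data, see \cite{BI}. Its basic question is therefore how many solutions \eqref{sys} has.

We fix $n<p<\infty$ and, as in \cite{DGH,Ngu1}, take $\tau\in W^{1,p}(M)$ and $\sigma\in\cT$, the Banach space of trace-free, divergence-free symmetric tensors of class $W^{1,p}$. Since $u$ determines $W$, we call $u\in W^{2,p}$ the solution, and we write $\cS(\sigma,\tau)$ for the set of solutions. A solution is \emph{non-degenerate} if the linearization of \eqref{sys} in $(u,W)$ has trivial kernel. A property is \emph{generic} if it holds outside a meagre set.

\medskip

When $\tau$ is constant the solution is unique if it exists, apart from one trivial scaling family (Isenberg \cite{Ise}). For arbitrary $\tau$, solutions exist if $g$ has positive Yamabe type and $\sigma\not\equiv0$ is small (Holst-Nagy-Tsogtgerel \cite{HNT}, Maxwell \cite{Max2}, Gicquaud-Ng\^o \cite{GN}). In that regime uniqueness is known under a volume bound (Gicquaud \cite{Gic}, Coudray-Gicquaud \cite{CG}). If $\tau$ has no zero, compactness is governed by the limit equation of Dahl-Gicquaud-Humbert \cite{DGH}; see also Anderson \cite{And}. Nguyen \cite{Ngu1,Ngu2} found data with at least two solutions. Maxwell \cite{Max3} found non-uniqueness, including exceptional one-parameter families of solutions, for symmetric data on flat tori with a discontinuous mean curvature. Numerical evidence of folds is given in \cite{DHKM}.

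The blow-up analysis of the constraints has been developed in the presence of a scalar field, in the focusing case where the critical term has the opposite sign. In dimensions $3\le n\le5$, stability was proved by Druet-Hebey \cite{DH} for the scalar equation. It was extended to the coupled system, on locally conformally flat manifolds, by Druet-Premoselli \cite{DP} and Premoselli \cite{Pre1}. Non-compact solution sets were constructed by Premoselli-Wei \cite{PW} for decoupled physical data when $n\ge7$. Premoselli \cite{Pre2} then constructed them for a fully coupled system when $n\ge6$, with coefficients that are not required to be physical. In both works the coefficients contain an infinite sequence of tuned bumps.

These results leave open whether non-compactness affects the physical coupled system, whether it occurs in dimension $3$, and whether it is exceptional. Our main result shows that it occurs in vacuum, in every dimension, and generically.

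\begin{theo}\label{main}
Let $n\ge3$ and $n<p<\infty$. For generic $(\sigma,\tau)\in\cT\times W^{1,p}(M)$ the following hold.
\begin{enumerate}
\item[(i)] All solutions of \eqref{sys} are non-degenerate. If $\tau$ vanishes somewhere, then $\cS(\sigma,\tau)$ is either empty or countably infinite.
\item[(ii)] Let $u\in\cS(\sigma,\tau)$, let $x_0$ be a zero of $\tau$, and let $U$ be a continuous positive superharmonic function on $\RR^n$. There are non-degenerate solutions $u_k\in\cS(\sigma,\tau)$ such that
\[ u_k\to u\ \text{ in } L^{\frac n{n-2}}(M)\text{ and in }C^0_{loc}(M\setminus\{x_0\}),\qquad \int_Mu_k^Ndv_g\to+\infty, \]
and
\[ H_k^{-1}u_k\big(\exp_{x_k}(\lambda_k\,\cdot)\big)\to U\ \text{ in }C^0_{loc}(\RR^n) \]
for some $x_k\to x_0$, $\lambda_k\to0$, $H_k\to+\infty$ and some isometries $T_{x_k}M\simeq\RR^n$.
\end{enumerate}
Moreover, for every fixed $\sigma\in\cT$ and generic $\tau\in W^{1,p}(M)$, assertion \emph{(ii)} holds for all non-degenerate $u$.
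\end{theo}

In particular the theorem applies in the regime of \cite{HNT,Max2}.

\begin{corol}\label{cor}
Assume that $g$ has positive Yamabe type. Let $\sigma\in\cT\setminus\{0\}$, let $R>0$, and let $t>0$ be small enough. For a generic sign-changing $\tau$ with $\|\tau\|_{W^{1,p}}<R$, the seed data $(t\sigma,\tau)$ have infinitely many solutions, with unbounded volumes.
\end{corol}

The range of $p$ in assertion (ii) is optimal.

\begin{theo}\label{lip}
Let $\sigma\in\cT$ and let $\tau$ be Lipschitz. If $u_k,u\in\cS(\sigma,\tau)$ and $u_k\to u$ in $L^{\frac n{n-2}}(M)$, then $u_k\to u$ in $C^1(M)$.
\end{theo}

In the asymptotically flat setting there is no restriction on the regularity. Consider \eqref{sys} on Euclidean $\RR^n$ with $\sigma=0$. We look for solutions with $u\to1$ at infinity and $\nabla u,\nabla W\in L^2$. Existence results on asymptotically Euclidean manifolds can be found in \cite{DIMM}.

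\begin{theo}\label{flat}
Let $n\ge3$ and $\frac n2+1<m\le\infty$. There is a neighbourhood $\cO$ of $0$ in $H^m(\RR^n)$ such that, for generic $\tau\in\cO$, this problem has infinitely many solutions whose ADM energies are finite and tend to $+\infty$. For $m=\infty$ the data and the solutions are smooth.
\end{theo}

\subsection{Strategy of the proof of Theorem \ref{main}}

In \eqref{sys} the critical term is defocusing, so the standard bubble is not available. A bubble has to be a solution of the whole coupled system on $\RR^n$ that decays like $|y|^{2-n}$, that is, a closed conformally flat vacuum universe. Section \ref{setting} defines the bubbles we need, and Section \ref{tech} contains three lemmas and the proof of Theorem \ref{lip}. The other sections are organized as follows.

\medskip
\noindent\textbf{Section \ref{homog}: Construction of bubbles.} A small compactly supported mean curvature produces an asymptotically flat solution, which we call a geon. Its mass is positive and of fourth order in the amplitude. A fine lattice of geons acts as a source, and the homogenized equation is close to the focusing equation
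\[ \kappa\triangle U=K(y)\,U^{\frac{n+6}{n-2}}, \]
where $K\ge0$ can be chosen freely. Suitable solutions of this equation are approximated by true bubbles. A finite-dimensional adjustment of the mean curvature cancels many moments of $U^Nd\tau$. This is needed because $U^{-N-1}$ grows at infinity.

\medskip
\noindent\textbf{Section \ref{gluing}: Gluing.} We attach a bubble of width $\lambda$ and height $H$ to a given solution, at a point near which $\tau$ vanishes. The two parameters are independent. When $H$ is almost $\lambda^{2-n}$, the change of $\tau$ is small in $W^{1,p}$, but the linearized system is not a small perturbation of a decoupled one. When $H=|\ln\lambda|$ the situation is reversed. Analytic continuation in $H$ carries non-degeneracy from the second regime to the first.

\medskip
\noindent\textbf{Sections \ref{conclusion} and \ref{euclid}: Baire arguments.} Non-degenerate solutions persist under perturbation. Hence the data that carry a given type of bubbling solution form an open and dense subset of the relevant open set.

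\medskip
We end with some remarks.
\begin{itemize}
\item As in \cite{Pre2}, the absence of a variational structure is handled by measuring remainders pointwise against the sum of the background solution and the bubble.
\item Effective matter produced by small-scale vacuum structure is an old theme, see Burnett \cite{Bur} and Huneau-Luk \cite{HL}. For the constraints, see Korzy\'nski \cite{Kor} and Touati \cite{Tou}. Here the conformal metric and $\sigma$ are fixed, and only $\tau$ oscillates. The scaling of our lattice is that of Cioranescu-Murat \cite{CM}.
\item The link between solutions with $\sigma=0$ and large solutions for small $\tau$ appears in \cite{Ngu1}. Asymptotically flat data of large mass that close up into a compact universe appear in \cite{BOM}.
\item We do not decide which data are solvable, nor whether generic \emph{smooth} data on a closed manifold have finitely many solutions. The spaces in Theorem \ref{flat} are unweighted, and the proof uses this.
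\end{itemize}

\section{Setting and notations}\label{setting}

We allow complex-valued unknowns with $\re u>0$, and use principal powers. The product $A\cdot B$ of tensors is complex bilinear, and $A^2=A\cdot A$. All the nonlinear maps below are then holomorphic and commute with complex conjugation. Thanks to the next lemma, we will seldom need to estimate their derivatives.

\begin{lemma}\label{persist}
Let $F$ be a bounded holomorphic map from a ball centred at a real point $\xi_0$ of a complex Banach space into that space. Assume that $F(\xi_0)=0$ and that $DF(\xi_0)$ is invertible. Let $F_\nu$ be holomorphic maps that commute with conjugation and converge to $F$ uniformly on the ball. For large $\nu$, $F_\nu$ has a unique zero $\xi_\nu$ in a fixed smaller ball. This zero is real, $\xi_\nu\to\xi_0$, and $DF_\nu(\xi_\nu)\to DF(\xi_0)$.
\end{lemma}

\begin{proof}
By the Cauchy estimates, $DF_\nu\to DF$ uniformly on smaller balls. Hence $\xi\mapsto\xi-DF(\xi_0)^{-1}F_\nu(\xi)$ is a $\frac12$-contraction of a fixed small ball. Its fixed point is real by uniqueness.
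\end{proof}

We also use the analytic Fredholm theorem. A real-analytic family of operators of the form identity minus compact on a compact interval, if invertible at one point, is invertible at all but finitely many points.

For a $1$-form $F$ on $M$ we set $\cA_gF=\cL_gW$, where $\dv_g\cL_gW=\alpha F$. This defines a classical pseudodifferential operator of order $-1$. Its Euclidean version $\cA_0$ is the convolution with a kernel that is homogeneous of degree $1-n$ and smooth away from $0$. We let $G_0=(\kappa\triangle)^{-1}$ be the Newtonian potential operator of $\RR^n$, and $B_R$ the ball of radius $R$ centred at $0$.

Let $\jy=(1+|y|^2)^{1/2}$. We denote by $L^\infty_a$ the space with norm $\sup\jy^a|f|$, and by $C_a$ its subspace of continuous functions. For $a>n$,
\begin{equation}\label{newton}
G_0:L^\infty_a\to C_{n-2}\ \text{ is compact, and }\ |\nabla G_0f|\lesssim\|f\|_{L^\infty_a}\jy^{1-n}.
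\end{equation}
A bounded family of $L^\infty_a$ that converges locally uniformly also converges in $L^\infty_{a'}$ for $a'<a$. We use this fact without further mention.

Let $P_1,\dots,P_J$ be a basis of the real vector fields on $\RR^n$ with polynomial coefficients of degree at most $4n$. For a compactly supported $1$-form $F$, define its moments $\mm(F)\in\CC^J$ by $\mm_a(F)=\int F\cdot P_a\,dy$. Fix real smooth $1$-forms $\beta_a$, compactly supported in $B_1$, with $\mm_a(\beta_b)=\delta_{ab}$, and set
\[ \Pi F=F-\sum_a\mm_a(F)\beta_a . \]
All the moments of $\Pi F$ vanish. If $F$ is supported in $B_R$, $R\ge1$, a Taylor expansion of the kernel gives
\begin{equation}\label{decay}
|\cA_0\Pi F(y)|\le C_R\|F\|_{L^1}|y|^{-5n}\qquad\text{for }|y|\ge2R.
\end{equation}
For $\tau\in C_c^\infty(\RR^n)$ and bounded continuous $U$ with $\re U\gtrsim\jy^{2-n}$, we let
\[ \cN(\tau,U)=\big(\cA_0\Pi(U^Nd\tau)\big)^2U^{-N-1}-\alpha\tau^2U^{N-1}. \]
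Since $|U|^{-N-1}\lesssim\jy^{3n-2}$, we have $\cN(\tau,U)\in C_{7n}$. Given functions $\theta_1,\dots,\theta_J$ and $z\in\CC^J$, we write $\theta_z=\sum_az_a\theta_a$.

\begin{defi}\label{bubble}
A \emph{regular bubble} consists of real functions $\tau_*,\theta_1,\dots,\theta_J\in C_c^\infty(\RR^n)$ and $U_*\in C_{n-2}$, with $U_*\gtrsim\jy^{2-n}$, such that the following hold, where $\tau_z=\tau_*+\theta_z$.
\begin{enumerate}
\item[(B1)] The map $(U,z)\mapsto\big(U-G_0\cN(\tau_z,U),\ \mm(U^Nd\tau_z)\big)$ of $C_{n-2}\times\CC^J$ vanishes at $(U_*,0)$, and its derivative there is invertible.
\item[(B2)] The operator $\Id-G_0L_*$ is invertible on $C_{n-2}$, where $A_*=\cA_0(U_*^Nd\tau_*)$ and
\[ L_*v=2NU_*^{-N-1}A_*\cdot\cA_0(U_*^{N-1}v\,d\tau_*)-\Big((N+1)A_*^2U_*^{-N-2}+\alpha(N-1)\tau_*^2U_*^{N-2}\Big)v . \]
\end{enumerate}
\end{defi}

By (B1), $U_*$ solves \eqref{sys} on $\RR^n$ with data $(0,\tau_*)$, and $|A_*|\lesssim\jy^{-5n}$. In particular $L_*$ maps $C_{n-2}$ into $C_{2n}$. Condition (B2) is non-degeneracy for the true system, without the projection $\Pi$.

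\section{Construction of vacuum bubbles by homogenization}\label{homog}

Let $T\in C_c^\infty(B_1)$ be real and even. For $v$ with values in a compact subset of $\{\re v>0\}$, set
\[ Q(v)=\big(\cA_0(v^NdT)\big)^2v^{-N-1}-\alpha T^2v^{N-1}. \]
This expression is homogeneous of degree $N-1$, and $|Q(v)|\lesssim\jy^{2-2n}$. Note that $2n-2>n$. For small $e\in\CC$, the contraction principle gives a unique solution close to $1$ in $L^\infty$ of
\[ v_e=1+e\,G_0Q(v_e). \]
It is even, and holomorphic in $e$. For $e>0$ it is the geon with mean curvature $\sqrt e\,T$, whose mass is proportional to
\[ \mu(e)=e\int_{\RR^n}Q(v_e)\,dy . \]
The next two lemmas are proved in Section \ref{tech}.

\begin{lemma}\label{mass}
One can choose $T$ so that $\mu(e)=\mu_2e^2+O(e^3)$ with $\mu_2>0$.
\end{lemma}

\begin{lemma}\label{profile}
Every continuous positive superharmonic function on $\RR^n$ is a locally uniform limit of functions $U_0=G_0\rho$, with $\rho\in C_c^\infty(\RR^n)$, $\rho\ge0$, $\rho\not\equiv0$, such that:
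\begin{enumerate}
\item[(a)] the operator $v\mapsto v-(2N-3)G_0(\rho U_0^{-1}v)$ is invertible on $C_{n-2}$;
\item[(b)] there are real $\theta_1,\dots,\theta_J\in C_c^\infty(B_1)$ with $\mm_a(U_0^Nd\theta_b)=\delta_{ab}$.
\end{enumerate}
\end{lemma}

The main result of this section is the following.

\begin{prop}\label{bubbles}
If $U_0$ is as in Lemma \ref{profile}, there are regular bubbles with $U_*$ arbitrarily close to $U_0$ in $C_{n-2}$.
\end{prop}

\begin{proof}
Fix $T$ as in Lemma \ref{mass}, and $R\ge2$ with $\operatorname{supp}\rho\subset B_{R-1}$. Take $\delta>0$ so small that $\|U-U_0\|_{C_{n-2}}\le2\delta$ implies $|U-U_0|\le U_0/10$. We will find $U_*$ within distance $2\delta$ of $U_0$. We use the space
\[ X=\{V\in C_{n-2}:\ V|_{B_{3R}}\in C^{0,1/2}\} \]
with its natural norm.

\medskip
\noindent\textbf{Step 1: The homogenized problem.} For large $\Lambda$, Lemma \ref{mass} allows us to define a small continuous function $b\ge0$, supported in $\operatorname{supp}\rho$, by
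\[ \Lambda U_0\,\mu(b^2U_0^{N-2})=\rho . \]
We have $\sup b\to0$ as $\Lambda\to\infty$. For $\|V-U_0\|_X<\delta$ and $|z|<1$, set
\[ \Psi(V,z)=G_0\big[\Lambda V\mu(b^2V^{N-2})+\cN(\theta_z,V)\big],\qquad F(V,z)=\big(V-\Psi(V,z),\ \mm(V^Nd\theta_z)\big). \]
Then $F(U_0,0)=0$. Since $\cN(\theta_z,V)$ is quadratic in $z$,
\[ DF(U_0,0)(v,z)=\big(v-G_0(\omega v),\,z\big),\qquad \omega=\Lambda\mu(e)+(N-2)\Lambda e\mu'(e),\quad e=b^2U_0^{N-2}. \]
By Lemma \ref{mass}, $\omega=(2N-3+O(e))\rho/U_0$. By (a), $\Id-G_0(\omega\,\cdot)$ is therefore invertible on $C_{n-2}$ for large $\Lambda$. It is also invertible on $X$, because $G_0(\omega\,\cdot)$ maps $C_{n-2}$ into $X$.

\medskip
\noindent\textbf{Step 2: The lattice of geons.} For small $\ve>0$ define $s$ by $s^{n-2}=\Lambda\ve^n$, so that $s/\ve\to0$ as $\ve\to0$. Let $y_j$ be the points of $\ve\mathbb Z^n\cap B_{R-1}$, and set
\[ b_j=b(y_j),\qquad \tau_j=\frac{b_j}{s}\,T\Big(\frac{\cdot-y_j}{s}\Big),\qquad \tau^\ve=\sum_j\tau_j,\qquad r_j=\Big\langle\frac{\cdot-y_j}{s}\Big\rangle . \]
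The open balls $D_j=B(y_j,\ve/2)$ are disjoint. Let $0\le\zeta_j\le1$ be cut-off functions supported in $D_j$, equal to $1$ on $B(y_j,\ve/4)$, with $|\nabla\zeta_j|\lesssim1/\ve$. For $\|U-U_0\|_{C_{n-2}}<2\delta$, let
\[ A_j=\cA_0(U^Nd\tau_j),\qquad q_j=\one_{D_j}\big(A_j^2U^{-N-1}-\alpha\tau_j^2U^{N-1}\big),\qquad \Gamma(U)=\sum_j\zeta_jG_0q_j . \]
By scaling and \eqref{newton}, with constants independent of $\Lambda$ and $\ve$,
\begin{equation}\label{local}
|A_j|\lesssim b_js^{-1}r_j^{1-n},\qquad |q_j|\lesssim b_j^2s^{-2}r_j^{2-2n},\qquad |G_0q_j|+sr_j|\nabla G_0q_j|\lesssim b_j^2r_j^{2-n}.
\end{equation}
We now fix $\Lambda$ so large that Step 1 applies, that $\|\Gamma(U)\|_{C_{n-2}}\le\delta/10$, and that the map in \eqref{cell} below is a $\frac12$-contraction. From now on constants may depend on $\Lambda$.

By the Cauchy estimates, $\|D\Gamma\|\le1/5$ on the ball of radius $3\delta/2$ about $U_0$. Thus, for $\|V-U_0\|_{C_{n-2}}<\delta$, the equation
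\begin{equation}\label{UV}
U=V+\Gamma(U)
\end{equation}
has a unique solution $U$ in that ball, and $U$ is holomorphic in $V$. With this $U$, define
\[ \Psi_\ve(V,z)=G_0\cN(\tau^\ve+\theta_z,U)-\Gamma(U),\qquad F_\ve(V,z)=\big(V-\Psi_\ve(V,z),\ \mm(U^Nd(\tau^\ve+\theta_z))\big). \]
Observe that
\begin{equation}\label{same}
V-\Psi_\ve(V,z)=U-G_0\cN(\tau^\ve+\theta_z,U),
\end{equation}
and that
\begin{equation}\label{split}
\Psi_\ve=\sum_j(1-\zeta_j)G_0q_j+G_0h,\qquad\text{where } h=\cN(\tau^\ve+\theta_z,U)-\sum_jq_j .
\end{equation}

\medskip
\noindent\textbf{Step 3: Convergence.} We show that $F_\ve\to F$ in $X\times\CC^J$ as $\ve\to0$, uniformly for $\|V-U_0\|_X<\delta$ and $|z|<1$. All error terms below are uniform in $V$, $z$ and $j$. We repeatedly use the bound
\begin{equation}\label{sum}
\sum_{j:\,|y-y_j|\ge\ve/4}\ve^n|y-y_j|^{-a}\lesssim\jy^{-a}\qquad(0<a<n).
\end{equation}

On the ball $\Omega=B_{\ve/2s}$, the function $\tilde U=U(y_j+s\,\cdot)$ is a fixed point of
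\begin{equation}\label{cell}
\tilde U\longmapsto V(y_j+s\,\cdot)+\zeta_j(y_j+s\,\cdot)\,b_j^2\,G_0\big[\one_\Omega Q(\tilde U)\big].
\end{equation}
On functions with $|\tilde U-U_0(y_j)|\le U_0(y_j)/2$, this map has Lipschitz constant at most $C\sup b^2$ for the sup norm, with $C$ independent of $\Lambda$ and $\ve$. Let $V_j=V(y_j)$ and $e_j=b_j^2V_j^{N-2}$. By homogeneity, $V_jv_{e_j}=V_j+b_j^2G_0Q(V_jv_{e_j})$. So $V_jv_{e_j}$ is a fixed point of \eqref{cell} up to an error $O(\ve^{1/2}+(s/\ve)^{n-2})$, and therefore $\sup_\Omega|\tilde U-V_jv_{e_j}|=o(1)$. Since $v_{e_j}$ is even and $dT$ has odd components, we deduce that
\begin{equation}\label{charges}
\int q_j=\ve^n\big(\Lambda V_j\mu(e_j)+o(1)\big),\qquad \int U^Nd\tau_j=o(\ve^n),\qquad \|U^Nd\tau_j\|_{L^1}+\|q_j\|_{L^1}\lesssim\ve^n .
\end{equation}

Consider the first sum in \eqref{split}. Its gradient is bounded, by \eqref{local} and \eqref{sum}. The terms with $|y-y_j|<\ve$ contribute $O(\ve^2)$. In each other term, replacing $q_j$ by a point mass at $y_j$ costs $O(\ve^{n+1}|y-y_j|^{1-n})$. By \eqref{charges} we are left with a Riemann sum for $G_0[\Lambda V\mu(b^2V^{N-2})]$, and the densities $V\mu(b^2V^{N-2})$ are equicontinuous. The sum thus converges to this potential in $C_{n-2}$, and in $X$ by interpolation.

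We turn to $h$. Outside $D_j$, \eqref{charges} and $s/\ve\to0$ give $|A_j|\le o(1)\ve^n|y-y_j|^{1-n}$. In the same way, $\mm(U^Nd\tau^\ve)=o(1)$. By \eqref{local}, $U-V$ is bounded, supported in $B_R$, and tends to $0$ in $L^t$ for all finite $t$. This proves the convergence of the second component of $F_\ve$. With \eqref{sum} and \eqref{decay}, it also gives
\begin{equation}\label{Asplit}
\begin{gathered}
\cA_0\Pi\big(U^Nd(\tau^\ve+\theta_z)\big)=\sum_j\one_{D_j}A_j+A',\\
|A'|\lesssim\jy^{-5n},\qquad \sup_{\RR^n}\big|A'-\cA_0\Pi(V^Nd\theta_z)\big|=o(1).
\end{gathered}
\end{equation}
Hence $h=\cN(\theta_z,V)+h_1+h_2$, where $h_1$ collects the cross terms $A_j\cdot A'$ and $\tau_j\theta_z$, and
\[ |h_1|\lesssim k_\ve:=\sum_j\one_{D_j}s^{-1}r_j^{1-n},\qquad |h_2|\lesssim\jy^{-7n},\qquad \|h_2\|_{L^1}=o(1). \]
It follows that $G_0h_2\to0$ in $X$. The $j$-th term of $k_\ve$ has integral $O(\ve^{n+1})$. Its convolutions with $|y|^{2-n}$ and $|y|^{1-n}$ are largest at $y_j$, where they are $O(s\ln(\ve/s))$ and $O(1)$ respectively. With \eqref{sum} we obtain
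\begin{equation}\label{keps}
\|G_0k_\ve\|_{C_{n-2}}=o(1),\qquad \sup|\nabla G_0h_1|\lesssim1 .
\end{equation}
So $G_0h_1\to0$ in $X$, and $F_\ve\to F$.

If $V$ only satisfies $\|V-U_0\|_{C_{n-2}}<\delta$, the bounds in \eqref{local} and the last bound in \eqref{charges} still hold. They give $|h|\lesssim k_\ve+\jy^{-7n}$, and they show that $\Psi_\ve$ is bounded in $X$ and that the moments are bounded. By the Cauchy estimates,
\begin{equation}\label{smoothing}
\Id-DF_\ve:\ C_{n-2}\times\CC^J\to X\times\CC^J\quad\text{is bounded near $(U_0,0)$, uniformly in $\ve$.}
\end{equation}

\medskip
\noindent\textbf{Step 4: Conclusion.} Lemma \ref{persist} gives real zeros $(V_\ve,z_\ve)\to(U_0,0)$ of $F_\ve$. At these points $DF_\ve$ and $\Id-D_V\Psi_\ve$ have uniformly bounded inverses on $X\times\CC^J$ and on $X$. By \eqref{smoothing} and the identity $(\Id-K)^{-1}=\Id+(\Id-K)^{-1}K$, the same is true with $C_{n-2}$ in place of $X$.

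Let $U_*$ correspond to $V_\ve$ through \eqref{UV}, and let $\tau_*=\tau^\ve+\theta_{z_\ve}$. Since $\Id-D\Gamma$ is invertible, \eqref{same} gives (B1). It also shows that
\[ \Id-G_0D_U\cN(\tau_*,U_*)=(\Id-D_V\Psi_\ve)(\Id-D\Gamma) \]
has a uniformly bounded inverse. Finally,
\[ L_*v-D_U\cN(\tau_*,U_*)v=2NU_*^{-N-1}A_*\cdot\sum_a\mm_a(U_*^{N-1}v\,d\tau_*)\,\cA_0\beta_a . \]
As $\|d\tau_*\|_{L^1}\lesssim1$, the right-hand side is at most $C\|v\|_{C_{n-2}}|A_*|U_*^{-N-1}$. Since $z_\ve\to0$, \eqref{Asplit} and \eqref{keps} show that $G_0(|A_*|U_*^{-N-1})\to0$ in $C_{n-2}$. Thus (B2) holds for small $\ve$.
\end{proof}

\section{Gluing a bubble at a zero of the mean curvature}\label{gluing}

\begin{prop}\label{glue}
Let $u_0\in\cS(\sigma,\bar\tau)$ be non-degenerate, and assume that $\bar\tau\in W^{1,p}(M)$ vanishes near $x_0$. Fix a regular bubble. For all small $\lambda>0$ there exist $t_\lambda\in C^\infty(M)$, $H_\lambda>0$ and a non-degenerate $u_\lambda\in\cS(\sigma,\bar\tau+t_\lambda)$ such that, as $\lambda\to0$,
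\begin{gather*}
\|t_\lambda\|_{W^{1,p}}\to0,\qquad u_\lambda\to u_0\ \text{ in }L^{N/2}(M)\text{ and in }C^0_{loc}(M\setminus\{x_0\}),\qquad \int_Mu_\lambda^Ndv_g\to\infty,\\
H_\lambda\to\infty,\qquad H_\lambda^{-1}u_\lambda(\exp_{x_0}(\lambda\,\cdot))\to U_*\ \text{ in }C^0_{loc}(\RR^n).
\end{gather*}
\end{prop}

\begin{proof}
Let $B_R$, $R\ge1$, contain the supports of $\tau_*$ and of the $\theta_a$. We use normal coordinates $x$ on a ball $B(x_0,2r_0)$ where $\bar\tau=0$, and we write $|x|$ for the distance to $x_0$ on all of $M$. Let $\chi$ be the indicator function of $B(x_0,r_0)$. If $r_0$ is small, there is a smooth function $S'$, equal to $S_g$ on $B(x_0,r_0)$, such that $\kappa\triangle_g+S'$ is coercive. Let $G$ be its inverse.

We recall the standard kernel estimates for the pseudodifferential operators $G$ and $\cA_g$. The kernel of $G$ is $O(d_g^{2-n})$, and the $k$-th derivatives of the kernel of $\cA_g$ are $O(d_g^{1-n-k})$. In the chart, these kernels differ from those of $G_0$ and $\cA_0$ by at most $C(|x|+|x'|)^{1/2}$ times $|x-x'|^{2-n}$ and $|x-x'|^{1-n}$ respectively. Let $F$ be a $1$-form supported in $B_R$ with $|F|\le1$, and rescale it componentwise. Then
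\begin{equation}\label{kernel}
\big|\cA_g\big(F(\cdot/\lambda)\big)\big|\lesssim\lambda\langle x/\lambda\rangle^{1-n},\qquad \big|\cA_g\big((\Pi F)(\cdot/\lambda)\big)\big|\lesssim\lambda\langle x/\lambda\rangle^{-5n},
\end{equation}
and $\lambda^{-1}\cA_g(F(\cdot/\lambda))(\lambda\,\cdot)\to\cA_0F$ locally uniformly, uniformly in $F$.

\medskip
\noindent\textbf{Step 1: An inner and an outer equation.} Let $\ell=|\ln\lambda|$, and
\[ H\in I_\lambda=[\ell,\ \lambda^{2-n}\ell^{-1}],\qquad \eta=\lambda^{-1}H^{-\frac2{n-2}},\qquad \gamma=\eta H^N=\lambda^{-1}H^{\frac{N+2}2}. \]
Then $\gamma^2H^{-N-1}=\eta^2H^{N-1}=H\lambda^{-2}$ and $\lambda^{-1}\le\gamma\le\lambda^{1-2n}$. Let $q=3n/4$, so that $G:L^q\to C^0$ is compact. To $(f,h,z)\in L^q(M)\times L^\infty_{n+1}\times\CC^J$ we associate
\begin{equation}\label{ansatz}
u=Gf+H\lambda^{-2}G\big[\chi\,h(\cdot/\lambda)\big],\qquad U=H^{-1}u(\lambda\,\cdot),\qquad t=\eta\,\tau_z(\cdot/\lambda),
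\end{equation}
and the tensors
\[ A^o=\sigma+\cA_g(u^Nd\bar\tau),\qquad A^i=\gamma\lambda^{-1}\cA_g\big((\Pi(U^Nd\tau_z))(\cdot/\lambda)\big). \]
We consider the system
\begin{equation}\label{inout}
\left\{\begin{aligned}
f&=(S'-S_g)u-\alpha\bar\tau^2u^{N-1}+\big[(A^o)^2+(1-\chi)A^i\cdot(A^i+2A^o)\big]u^{-N-1},\\
h&=\lambda^2H^{-1}\big[\chi A^i\cdot(A^i+2A^o)u^{-N-1}-\alpha t^2u^{N-1}\big](\lambda\,\cdot),\\
0&=\mm(U^Nd\tau_z).
\end{aligned}\right.
\end{equation}
The third equation implies $A^i=\cA_g(u^Ndt)$. Since $\bar\tau t=0$, a real solution of \eqref{inout} with $u>0$ gives $u\in\cS(\sigma,\bar\tau+t)$.

We compare \eqref{inout} with the following decoupled system, in which $w=Gf$:
\begin{equation}\label{limit}
\left\{\begin{aligned}
f&=(S'-S_g)w-\alpha\bar\tau^2w^{N-1}+\big(\sigma+\cA_g(w^Nd\bar\tau)\big)^2w^{-N-1},\\
h&=\cN(\tau_z,G_0h),\qquad 0=\mm\big((G_0h)^Nd\tau_z\big).
\end{aligned}\right.
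\end{equation}
It has the solution $\xi_0=((\kappa\triangle_g+S')u_0,\ \kappa\triangle U_*,\ 0)$. Its linearization at $\xi_0$ is of the form identity minus compact. It is injective by (B1) and the non-degeneracy of $u_0$, hence invertible.

\medskip
\noindent\textbf{Step 2: Resolution.} Fix a small ball about $\xi_0$ on which $\re w\gtrsim1$ and $\re G_0h\gtrsim\jy^{2-n}$. We claim that the right-hand sides of \eqref{inout} converge to those of \eqref{limit} as $\lambda\to0$, uniformly on this ball and in $H\in I_\lambda$.

Let $\mathcal B=H\langle x/\lambda\rangle^{2-n}$. The kernel estimates give $|u-w|\lesssim\mathcal B$ on $M$, and
\[ |(u-w)(x)-H\,G_0h(x/\lambda)|\lesssim(\lambda+|x|)^{1/2}\mathcal B(x)\qquad\text{for }|x|\le r_0/2 . \]
So $\re(u-w)\gtrsim\mathcal B$ on a fixed small ball about $x_0$. Moreover $\mathcal B\le\ell^{-1}|x|^{2-n}$, which tends to $0$ outside any such ball. Since $H\to\infty$, we conclude that
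\begin{equation}\label{pointwise}
1+\mathcal B\lesssim\re u\le|u|\lesssim1+\mathcal B,\qquad u\to w\text{ in }C^0_{loc}(M\setminus\{x_0\}),\qquad U\to G_0h\text{ in }C^0_{loc}(\RR^n).
\end{equation}

In the first equation, $S'-S_g$ and $\bar\tau$ vanish near $x_0$, and $A^o$ converges uniformly. The function $u^{-N-1}$ is bounded. By \eqref{kernel}, $(1-\chi)|A^i|\lesssim\gamma\lambda^{5n}\to0$. This gives the convergence in $L^q$.

The right-hand side of the second equation equals
\[ \Big[\chi\,\frac{A^i}\gamma\cdot\frac{A^i+2A^o}\gamma\Big](\lambda\,\cdot)\ U^{-N-1}-\alpha\tau_z^2U^{N-1}. \]
By \eqref{kernel} and \eqref{pointwise} it is $O(\jy^{-5n+3n-2})$. Since $\gamma\to\infty$, it converges locally uniformly to $\cN(\tau_z,G_0h)$, and therefore in $L^\infty_{n+1}$. The convergence of the moments is clear, and the claim follows.

By Lemma \ref{persist}, for small $\lambda$ and every $H\in I_\lambda$, system \eqref{inout} has a unique solution $\xi(\lambda,H)$ in a fixed small ball. This solution is real, it tends to $\xi_0$ uniformly in $H$, and the linearization of \eqref{inout} there is invertible. For fixed $\lambda$ the system is analytic in $H$. By the implicit function theorem and uniqueness, $\xi(\lambda,H)$ is real-analytic in $H\in I_\lambda$.

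\medskip
\noindent\textbf{Step 3: Non-degeneracy for $H=\ell$.} Step 2 does not give the non-degeneracy of $u$, because \eqref{inout} contains the projection $\Pi$ and the additional unknown $z$. Take $H=\ell$, and let $u,t,A^o,A^i$ correspond to $\xi(\lambda,\ell)$. For $v\in C^0(M)$, set
\begin{gather*}
\dot A^o=N\cA_g(u^{N-1}v\,d\bar\tau),\qquad \dot A^i=N\cA_g(u^{N-1}v\,dt),\\
Z(v)=\Big[2A^i\cdot(\dot A^i+\dot A^o)-(N+1)A^i\cdot(A^i+2A^o)\frac vu\Big]u^{-N-1}-\alpha(N-1)t^2u^{N-2}v .
\end{gather*}
The linearization of \eqref{sys} at $u$, with the data held fixed, reads
\begin{equation}\label{lin}
v=G\dot f+H\lambda^{-2}G[\chi\,\dot h(\cdot/\lambda)],
\end{equation}
where $\dot h=\lambda^2H^{-1}(\chi Z(v))(\lambda\,\cdot)$ and
\[ \dot f=\big(S'-S_g-\alpha(N-1)\bar\tau^2u^{N-2}\big)v+\Big[2A^o\cdot(\dot A^o+\dot A^i)-(N+1)(A^o)^2\frac vu\Big]u^{-N-1}+(1-\chi)Z(v). \]
Substituting \eqref{lin} in these two formulas defines a linear operator $K_\lambda$ on $L^q\times L^\infty_{n+1}$. If $v$ solves the linearized system, then $(\dot f,\dot h)$ is a fixed point of $K_\lambda$.

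Let $(\dot f,\dot h)$ range over the unit ball, and define $v$ by \eqref{lin}. As in Step 2, $|v|\lesssim u$, $v\to G\dot f$ locally uniformly away from $x_0$, and $H^{-1}v(\lambda\,\cdot)\to G_0\dot h$ locally uniformly. By \eqref{kernel}, $|\dot A^i|\lesssim\gamma\langle x/\lambda\rangle^{1-n}$. Since $(n-1)q>n$,
\[ \|\dot A^i\|_{L^q}\lesssim\gamma\lambda^{n/q}=\lambda^{1/3}\ell^{\frac{N+2}2}\longrightarrow0 . \]
This is where we use $H=\ell$. It shows that the term $A^o\cdot\dot A^iu^{-N-1}$ is negligible.

Every term of $Z(v)$ contains $A^i$ or $t$. Hence $(1-\chi)Z(v)\to0$ uniformly, while $\lambda^2H^{-1}(\chi Z(v))(\lambda\,\cdot)$ is $O(\jy^{-2n-2})$ and converges locally uniformly to $L_*G_0\dot h$. The other terms are treated as in Step 2. So $K_\lambda$ converges in norm to the diagonal operator whose entries are $L_*G_0$ and the derivative of the first right-hand side of \eqref{limit}. By (B2) and the non-degeneracy of $u_0$, the identity minus this limit is invertible. Thus $\Id-K_\lambda$ is invertible for small $\lambda$, and $u$ is non-degenerate.

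\medskip
\noindent\textbf{Step 4: Choice of the height.} Fix a small $\lambda$. After composition with $G$, the linearization of \eqref{sys} along $\xi(\lambda,H)$ is a real-analytic family of operators on $C^0(M)$, of the form identity minus compact. It is invertible at $H=\ell$, hence for all but finitely many $H\in I_\lambda$. Choose such a value $H_\lambda\ge\frac12\lambda^{2-n}\ell^{-1}$, and let $u_\lambda$ and $t_\lambda$ be given by \eqref{ansatz}. Then $\eta\lesssim\lambda\ell^{\frac2{n-2}}$, and
\[ \|t_\lambda\|_{W^{1,p}}\lesssim\ell^{\frac2{n-2}}\lambda^{\frac np},\qquad \int_M\mathcal B^{N/2}dv_g\lesssim\ell^{1-\frac N2},\qquad \int_Mu_\lambda^Ndv_g\gtrsim H_\lambda^N\lambda^n=\eta^{-n}. \]
The proposition follows from these estimates, from $|u-w|\lesssim\mathcal B$, from \eqref{pointwise}, and from $\xi(\lambda,H_\lambda)\to\xi_0$.
\end{proof}

\section{Concluding argument}\label{conclusion}

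We need one more lemma, proved in Section \ref{tech}.

\begin{lemma}\label{sard}
For generic $(\sigma,\tau)\in\cT\times W^{1,p}(M)$, all solutions of \eqref{sys} are non-degenerate.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal D$ be either $\cT\times W^{1,p}$ or $\{\sigma\}\times W^{1,p}$. By the implicit function theorem and separability, there are countably many continuous branches of non-degenerate solutions $u^{(i)}:\cO_i\to C^0(M)$, with $\cO_i$ open in $\mathcal D$, whose graphs contain all non-degenerate solutions. Let $B$ range over a countable basis of open balls of $M$. Let $(U_j)_j$ be a sequence of continuous positive superharmonic functions that is dense among such functions in $C^0_{loc}(\RR^n)$.

Let $\cO_{i,B}$ be the open set of $(\sigma,\tau)\in\cO_i$ such that $\tau$ takes both signs in $B$. For $k\ge1$, let $\cO_{i,B,j,k}\subset\cO_{i,B}$ consist of the data having a non-degenerate solution $u'$ with $\int_M(u')^Ndv_g>k$ and
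\[ \|u'-u^{(i)}\|_{L^{N/2}}+\sup_{M\setminus B}|u'-u^{(i)}|+\sup_{|y|\le k}\big|H^{-1}u'(\exp_x\lambda y)-U_j(y)\big|<\frac1k \]
for some $x\in B$, some orthonormal frame at $x$, some $\lambda<1/k$ and some $H>k$. Here $u^{(i)}=u^{(i)}(\sigma,\tau)$. This set is open, because $u'$ persists under perturbation of the data.

It is also dense in $\cO_{i,B}$. Indeed, let $(\sigma,\tau)\in\cO_{i,B}$, and let $x\in B$ be a zero of $\tau$. The truncation $\bar\tau=\operatorname{sign}(\tau)(|\tau|-a)_+$ vanishes near $x$, and it tends to $\tau$ in $W^{1,p}$ as $a\to0^+$. By Lemma \ref{profile} and Proposition \ref{bubbles}, there is a regular bubble with $|U_*-U_j|<\frac1{2k}$ on $\overline{B_k}$. We apply Proposition \ref{glue} to this bubble and to $u_0=u^{(i)}(\sigma,\bar\tau)$. It gives elements of $\cO_{i,B,j,k}$ that converge to $(\sigma,\bar\tau)$.

Each set $\cO_{i,B}\setminus\cO_{i,B,j,k}$ is thus nowhere dense. So are the closed sets $\{\min_{\overline B}\tau=0\}$ and $\{\max_{\overline B}\tau=0\}$, as one sees by adding constants to $\tau$. Take $(\sigma,\tau)$ outside the union of all these sets. Then $\tau$ takes both signs in every neighbourhood of each of its zeros, and every non-degenerate solution is some $u^{(i)}(\sigma,\tau)$. Letting $B$ shrink to $x_0$, $U_j\to U$ and $k\to\infty$, we obtain (ii) for all non-degenerate $u$.

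This proves the last assertion of the theorem and, with Lemma \ref{sard}, assertion (ii). Non-degenerate solutions are isolated in the separable space $C^0(M)$, so there are at most countably many. Assertion (i) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The data $(\sigma,0)$ have a solution $u$ \cite{Ise,Max1}. It is non-degenerate, because $\kappa\triangle_g+S_g+(N+1)|\sigma|^2u^{-N-2}$ is coercive. Hence $(\sigma,\tau)$ has a non-degenerate solution for all small $\tau$. As in \cite{GN}, we use the invariance of \eqref{sys} under
\begin{equation}\label{scaling}
(u,W,\sigma,\tau)\longmapsto\big(au,\ a^{\frac{N+2}2}W,\ a^{\frac{N+2}2}\sigma,\ a^{-\frac2{n-2}}\tau\big),\qquad a>0.
\end{equation}
It shows that, for small $t$, the data $(t\sigma,\tau)$ have a non-degenerate solution whenever $\|\tau\|_{W^{1,p}}<R$. The last assertion of Theorem \ref{main} now applies.
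\end{proof}

\section{Smooth mean curvatures on Euclidean space}\label{euclid}

In this section we prove Theorem \ref{flat}. Let $E$ be the Banach algebra of continuous functions $v$ on $\RR^n$ that tend to $0$ at infinity and satisfy $\nabla v\in L^2$. With $u=1+v>0$, the problem reads
\begin{equation}\label{AE}
v=G_0\big[A^2u^{-N-1}-\alpha\tau^2u^{N-1}\big],\qquad A=\cA_0(u^Nd\tau).
\end{equation}
Let $\tau\in H^1\cap W^{1,\infty}$, a space that contains $H^m$. The kernel of $\cA_0$ lies in $L^1+L^2$, so $A\in L^\infty$. We also have
\[ A=\cA_0d(u^N\tau)-\cA_0\big(\tau\,d(u^N)\big)\in L^2, \]
because $\cA_0d$ is bounded on $L^2$ and $\cA_0$ maps $L^{\frac{2n}{n+2}}$ into $L^2$. The bracket in \eqref{AE} thus lies in $L^1\cap L^\infty$, which $G_0$ maps into $E$. These estimates are multilinear, so \eqref{AE} is an analytic equation in $(\tau,v)$. Its solutions are smooth if $\tau$ is. The ADM energy of $u^{N-2}dy^2$ is a dimensional multiple of
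\[ \mathcal E(u)=\int_{\RR^n}\kappa\triangle u\,dy, \]
which is the integral of the bracket and depends continuously on $(\tau,v)$.

By the implicit function theorem at $(0,0)$, all $\tau$ in an open neighbourhood $\cO$ of $0$ in $H^m$ have a non-degenerate solution, by which we mean that the linearization is invertible on $E$. Let $\cO_k$ be the set of $\tau\in\cO$ that have a non-degenerate solution with $\mathcal E>k$. This set is open. By Baire's theorem, it suffices to approximate any $\tau^0\in\cO\cap C_c^\infty$ by elements of $\cO_k$.

When $\tau\in C_c^\infty$, the bracket in \eqref{AE} is $O(\jy^{2-2n})$, and so is its derivative in any bounded direction. Solutions and bounded elements of the kernel then lie in $C_{n-2}\cap E$, and the linearization is the identity minus a compact operator. So non-degeneracy may be checked in any of the spaces $E$, $C_{n-2}$ or $C_{1/2}$.

\medskip
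\noindent\textbf{Step 1: Large solutions for small mean curvatures.} Fix a regular bubble. For small $a>0$, consider in $C_{n-2}\times\CC^J$ the system
\[ U=G_0\cN(\tau_z,a+U),\qquad \mm\big((a+U)^Nd\tau_z\big)=0 . \]
On a ball about $(U_*,0)$, $\cN(\tau_z,a+U)$ is bounded in $C_{7n}$, and it converges locally uniformly to $\cN(\tau_z,U)$ as $a\to0$. Lemma \ref{persist} and (B1) give solutions $(U_a,z_a)\to(U_*,0)$. The function $a+U_a$ solves \eqref{sys} and tends to $a$ at infinity. Its tensor $A$ is uniformly $O(\jy^{-5n})$, so its linearization on $C_{n-2}$ converges in norm to $\Id-G_0L_*$.

By (B2) and \eqref{scaling}, $u^1=1+U_a/a$ is a non-degenerate solution of \eqref{AE} for $\tau^1=a^{\frac2{n-2}}\tau_{z_a}$. As $a\to0$, we have $\tau^1\to0$ in $C_c^\infty$ and $a\,\mathcal E(u^1)\to\int\kappa\triangle U_*$. This limit is positive, since $U_*\gtrsim\jy^{2-n}$.

\medskip
\noindent\textbf{Step 2: Superposition.} Let $u^0$ be a non-degenerate solution for $\tau^0$, and fix $a$. For $\xi\in\RR^n$, let a subscript $\xi$ denote translation by $\xi$, and take $\tau=\tau^0+\tau^1_\xi$. For $(w^0,w^1)$ near $(u^0-1,u^1-1)$ in $C_{1/2}\times C_{1/2}$, set
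\[ u=1+w^0+w^1_\xi,\qquad A=\cA_0(u^Nd\tau^0),\qquad A'=\cA_0(u^Nd\tau^1_\xi). \]
For large $|\xi|$ we have $\re u\gtrsim1$. Consider the system
\begin{equation}\label{two}
\begin{aligned}
w^0&=G_0\big[A\cdot(A+2A')u^{-N-1}-\alpha(\tau^0)^2u^{N-1}\big],\\
w^1_\xi&=G_0\big[(A')^2u^{-N-1}-\alpha(\tau^1_\xi)^2u^{N-1}\big].
\end{aligned}
\end{equation}
The cross term satisfies
\[ |A\cdot A'|\lesssim\jy^{1-n}\langle y-\xi\rangle^{1-n}\lesssim|\xi|^{-1}\big(\jy^{-5/2}+\langle y-\xi\rangle^{-5/2}\big). \]
By the first inequality it tends to $0$ in $L^1$ as $|\xi|\to\infty$. By the second, its potential is $O(|\xi|^{-1/2})$ in $C_{1/2}$. Once the second equation is translated back, the other sources are $O(\jy^{2-2n})$ and converge locally uniformly. So \eqref{two} converges, uniformly on a ball, to the two uncoupled equations \eqref{AE} for $\tau^0$ and $\tau^1$.

Lemma \ref{persist} gives a solution $u$ for $\tau$, with $\mathcal E(u)\to\mathcal E(u^0)+\mathcal E(u^1)$. It is non-degenerate. Indeed, splitting the source as in \eqref{two} writes any element of its kernel as $\dot w^0+\dot w^1_\xi$, where $(\dot w^0,\dot w^1)$ solves the linearization of \eqref{two} and therefore vanishes.

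The norms of $H^m$ are translation invariant. Taking $a$ small and then $|\xi|$ large, we obtain elements of $\cO_k$ arbitrarily close to $\tau^0$. This proves Theorem \ref{flat}.\qed

\section{Technical results}\label{tech}

\subsection{The mass of a geon: proof of Lemma \ref{mass}}

Write $\partial^2=\sum_i\partial_i^2$, and take $T=\partial^2\varphi$ with $\varphi\in C_c^\infty(\RR^n)$ even. Replacing $T$ by $LT(L\,\cdot)$ multiplies $\mu$ by $L^{2-n}$, so the size of the support is irrelevant. We have $A:=\cA_0dT=\nabla^2\varphi-\frac Tn\Id$, and thus
\[ q:=Q(1)=|\nabla^2\varphi|^2-T^2=\partial^2|\nabla\varphi|^2-\partial_i\partial_j(\partial_i\varphi\,\partial_j\varphi). \]
So $\int q=0$, and $\mu(e)=\mu_2e^2+O(e^3)$ with $\mu_2=\int DQ(1)w$ and $w=G_0q$. Here
\[ DQ(1)w=2NA\cdot\cA_0(w\,dT)-(N+1)A^2w-\alpha(N-1)T^2w . \]
The tensor $\cA_0(w\,dT)$ is trace-free and has divergence $\alpha w\,dT$. Therefore $\int A\cdot\cA_0(w\,dT)=-\alpha\int w\nabla\varphi\cdot\nabla T$. Using $A^2=q+\alpha T^2$ and $2\alpha N=N+2$, we find
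\begin{equation}\label{mu2}
\mu_2=-\int w\,\big((N+1)q+(N+2)r\big)\,dy,
\end{equation}
where
\[ r=\dv(T\nabla\varphi)=\partial_i\partial_j(\partial_i\varphi\,\partial_j\varphi)-\tfrac12\partial^2|\nabla\varphi|^2 . \]

Now let $\varphi=\zeta_L(\cos y_1+\cos y_2)$, where $\zeta_L=\zeta(\cdot/L)$ and $\zeta\in C_c^\infty(B_1)$ is even and non-zero. Set $c=\cos y_1\cos y_2$. Up to errors that are $O(1/L)$ and supported in $B_L$,
\[ q=-2\zeta_L^2c,\qquad r=\zeta_L^2(\cos2y_1+\cos2y_2+2c). \]
Let $\tilde w=-\kappa^{-1}\zeta_L^2c$. Then $\triangle(w-\tilde w)$ is $O(1/L)$ and supported in $B_L$, so $\|\nabla^2(w-\tilde w)\|_{L^2}=O(L^{\frac n2-1})$. Both $q$ and $r$ are double divergences of bounded tensors supported in $B_L$. After two integrations by parts, replacing $w$ by $\tilde w$ in \eqref{mu2} therefore costs $O(L^{n-1})$. The mean of $c^2$ is $\frac14$, and the mean of $c\cos2y_i$ is $0$. Hence
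\[ L^{-n}\mu_2\longrightarrow\frac{2(N+2)-2(N+1)}{4\kappa}\int\zeta^4=\frac1{2\kappa}\int\zeta^4>0\qquad\text{as }L\to\infty .\qed \]

\subsection{Choice of the profile: proof of Lemma \ref{profile}}

Let $U$ be continuous, positive and superharmonic. The function $\min(U,t\jy^{2-n})$ is superharmonic, tends to $0$ at infinity, and equals $U$ on any given ball when $t$ is large. Its mollifications are Newtonian potentials of smooth non-negative densities. By Dini's theorem, cutting off such a density far away changes its potential arbitrarily little on the given ball. After adding a small bump, it suffices to approximate $G_0\rho$, where $\rho\in C_c^\infty$, $\rho\ge0$, and $\rho>0$ on $\overline{B_1}$.

Consider first $\rho^\sharp=\kappa\triangle\jy^{2-n}$, for which $\rho^\sharp/G_0\rho^\sharp=\kappa n(n-2)\jy^{-4}$. By stereographic projection, the equation $\triangle v=\nu\,n(n-2)\jy^{-4}v$ has a non-zero solution in $C_{n-2}$ exactly when
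\[ \nu=\nu_k=\frac{(2k+n)(2k+n-2)}{n(n-2)}\qquad\text{for some integer }k\ge0 . \]
Since $\nu_1<2N-3=\frac{n+6}{n-2}<\nu_2$, condition (a) holds for $\rho^\sharp$. By continuity in operator norm, it holds for a compactly supported cut-off $\rho^\flat$ of $\rho^\sharp$. By the analytic Fredholm theorem, it then holds for $(1-t)\rho+t\rho^\flat$ for all but finitely many $t\in[0,1]$. So we may assume that $\rho$ satisfies (a).

For $w\in C^1(\overline{B_1})$, let $D(w)$ be the Gram determinant in $L^2(B_1)$ of the functions $w\dv P_a+N\nabla w\cdot P_a$. It is a homogeneous polynomial in $w$. Choose $w_0\in C_c^\infty(B_1)$ equal to $1,y_1,\dots,y_n$ on $n+1$ disjoint balls. Suppose that a polynomial field $P$ satisfies $w_0\dv P+N\nabla w_0\cdot P=0$. The first ball gives $\dv P\equiv0$, and the others give $P\equiv0$. Thus $D(w_0)\ne0$, and $t\mapsto D(G_0\rho+tw_0)$ is a non-zero polynomial.

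For small $t\ne0$, the density $\rho+t\kappa\triangle w_0$ is non-negative and satisfies (a), and its potential $U_0$ satisfies $D(U_0)\neq0$. The functions $\dv(U_0^NP_a)$ are then linearly independent on $B_1$. Since $\mm_a(U_0^Nd\theta)=-\int\theta\dv(U_0^NP_a)$, this gives (b).\qed

\subsection{Generic non-degeneracy: proof of Lemma \ref{sard}}

We first show that a generic $\sigma\in\cT$ belongs to $W^{2,p}(B)$ for no ball $B$. The York projection $\Id-\alpha^{-1}\cA_g\dv_g$ onto $\cT$ is a pseudodifferential operator of order $0$. Its principal symbol at a covector $\xi$ is the projection onto the trace-free tensors that annihilate $\xi$, and this is non-zero because $n\ge3$. Testing on oscillating tensors shows that the operator is not bounded from $W^{1,p}(M)$ to $W^{2,p}(B)$. By the closed graph theorem, $\{\sigma\in\cT:\sigma|_B\in W^{2,p}\}$ is a proper subspace of $\cT$. Being a continuous linear image of a Banach space, it is meagre. It remains to let $B$ range over a countable basis.

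Consider the smooth map
\[ \mathcal F(\sigma,\tau,u)=\kappa\triangle_gu+S_gu+\alpha\tau^2u^{N-1}-A^2u^{-N-1}\in L^p,\qquad A=\sigma+\cA_g(u^Nd\tau)=\sigma+\cL_gW, \]
defined for positive $u\in W^{2,p}$. The operator $D_u\mathcal F$ is Fredholm of index $0$. We claim that the full derivative $D\mathcal F$ is onto at every zero for which $\tau$ is smooth and $\sigma$ is nowhere $W^{2,p}$.

Its range is closed, so let $\phi\in L^{p'}$ annihilate it, and set $\psi=\phi u^{-N-1}$. Varying $u$ gives
\[ \kappa\triangle_g\phi+\big(S_g+\alpha(N-1)\tau^2u^{N-2}+(N+1)A^2u^{-N-2}\big)\phi=2Nu^{N-1}d\tau\cdot\cA_g^*(\psi A). \]
Since $A\in W^{1,p}$, elliptic regularity gives $u,W,\phi,\psi\in W^{3,p}$. Varying $\sigma$ shows that $\psi A$ is orthogonal to $\cT$, so $\psi A=\cL_gY$ for some $Y\in W^{2,p}$. The tensor $P=\cL_g(\psi W)-\psi\cL_gW$ is bilinear in $d\psi$ and $W$, so it belongs to $W^{2,p}$. We have
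\[ \cL_g(Y-\psi W)=\psi\sigma-P,\qquad \dv_g\cL_g(Y-\psi W)=\sigma(\nabla\psi,\cdot)-\dv_gP\in W^{1,p}. \]
Hence $Y-\psi W\in W^{3,p}$, and $\psi\sigma\in W^{2,p}$. By the choice of $\sigma$ this forces $\psi\equiv0$, which proves the claim.

Let $\mathcal C_k$ be the set of data having a solution $u$, with $\frac1k\le u\le k$, at which $D\mathcal F$ is not onto. This set is closed, by elliptic estimates and because surjectivity is an open condition. By the claim it has empty interior. The zeros of $\mathcal F$ at which $D\mathcal F$ is onto form a separable Banach manifold. Its projection to the space of data is a smooth Fredholm map of index $0$, whose critical points are the degenerate solutions. By the Sard-Smale theorem \cite{Sma} its critical values form a meagre set. Outside the union of this set and of the $\mathcal C_k$, all solutions are non-degenerate.\qed

\subsection{Lipschitz mean curvatures: proof of Theorem \ref{lip}}

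Suppose that, along a subsequence, $H_k=\max u_k=u_k(x_k)\to\infty$. Let $r_k=H_k^{-\frac1{n-2}}$, so that $H_k^{N/2}r_k^n=1$. The functions $u_k^{N/2}$ are uniformly integrable, so
\[ \omega_k:=\sup_{x\in M}\int_{B(x,\sqrt{r_k})}u_k^{N/2}dv_g\longrightarrow0 . \]
Let $A_k=\sigma+\cA_g(u_k^Nd\tau)$. Since $d\tau$ is bounded, $|A_k(x)|\lesssim1+\int_Md_g(x,\cdot)^{1-n}u_k^N\,dv_g$. For fixed $\delta>0$, we split this integral at the distances $\delta r_k$ and $\sqrt{r_k}$, and obtain
\[ |A_k|\lesssim1+H_k^Nr_k\Big(\delta+\delta^{1-n}\omega_k+r_k^{\frac{n-1}2}\Big). \]
Thus $\sup|A_k|=o(H_k^Nr_k)$.

By \eqref{sys}, $\triangle_g(u_k^{N+2})\le C(H_k^{N+2}+|A_k|^2)$. The mean value inequality on $B(x_k,r_k)$ gives
\begin{align*}
H_k^{N+2}&\lesssim r_k^{-n}\int_{B(x_k,r_k)}u_k^{N+2}dv_g+r_k^2\big(H_k^{N+2}+\sup|A_k|^2\big)\\
&\le(\omega_k+r_k^2)H_k^{N+2}+o\big(H_k^{2N}r_k^4\big).
\end{align*}
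Since $H_k^{2N}r_k^4=H_k^{N+2}$, this is a contradiction.

So $(u_k)_k$ is bounded, and $\kappa\triangle_gu_k+Cu_k\ge0$ for some $C>0$. The positivity of the Green function gives $\min u_k\gtrsim\int_Mu_k\,dv_g\gtrsim1$. The sequence is then bounded in $W^{2,p}$, and it converges to $u$ in $C^1(M)$.\qed

\end{document}
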